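\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb{Z}}
\def\G{\mathcal{G}}

\begin{document}

\title{Symplectic fillings of spherical and Seifert fibered 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to diffeomorphism, the minimal symplectic fillings of every contact $3$--manifold with finite fundamental group. On the link of a quotient surface singularity, every minimal filling of every contact structure is a Milnor fiber of the singularity, and we determine the fillings of each contact structure. With the opposite orientation, every minimal filling is made from two fillings of lens spaces and one round $1$--handle. The latter is a special case of a classification of the exact fillings of all zero-twisting contact structures on Seifert fibered spaces, with any orientable base and any number of singular fibers.
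\end{abstract}

\maketitle

\section{Introduction}

The classification of symplectic fillings began with manifolds whose fundamental group is finite. Eliashberg \cite{El90} treated $S^3$, McDuff \cite{McD} the universally tight structure on $L(p,1)$, and Lisca \cite{Li08} the universally tight structure on every lens space. The virtually overtwisted structures on lens spaces were settled by Etnyre and Roy \cite{ER} and, independently, by Christian and Li \cite{CL}. Both papers use Menke's theorem \cite{CM} that a filling splits along a mixed torus in its boundary.

Much less is known when the fundamental group is finite but not cyclic. With one of its orientations such a manifold is the link of a quotient singularity. The fillings of its Milnor fillable contact structure $\xi_{can}$ were classified by Ohta and Ono \cite{OO05} and Bhupal and Ono \cite{BO}, and were identified with Milnor fibers by Park, Park, Shin, and Urz\'ua \cite{PPSU}. This leaves all the other tight structures on the link, and all the tight structures for the opposite orientation. Lisca \cite{Li98} showed that their fillings are negative definite and need not exist. Matkovi\v{c} \cite{Mat} studied which zero-twisting structures on small Seifert fibered spaces are fillable, and Etnyre, Ozbagci, and Tosun \cite{EOT} studied fillings by rational homology balls. Christian and Li \cite{CL} used Menke's theorem to reduce the classification, for large families of Seifert fibered spaces, to the case of universally tight or Milnor fillable structures.

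In this paper we finish the classification for all finite fundamental groups. Two kinds of contact structures are not reached by the method used for lens spaces. The first kind is invariant under the circle action, and the tori in its singular fiber neighborhoods need not be mixed. We treat these by compactifying a filling to a ruled surface, and the argument applies to Seifert fibered spaces in general. The second kind comes from a plumbing in which stabilizations of opposite sign are separated by the trivalent vertex. Here we find a mixed torus that is not visible in the surgery diagram. Splitting along it can produce a manifold of the first kind, so the two orientations must be studied together.

\subsection{Consequences of the classification}
We begin with consequences that need no notation. A filling is a strong symplectic filling unless we say otherwise, and diffeomorphisms preserve orientation.

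\begin{theorem}\label{spherical}
Let $X$ be a minimal filling of a contact $3$--manifold $(M,\xi)$ with finite fundamental group.
\begin{enumerate}
\item If $M$ is oriented as the link of a quotient singularity, then $X$ is diffeomorphic to a Milnor fiber of that singularity.
\item Otherwise $X$ is obtained by attaching one round $1$--handle to $X_1\sqcup X_2$, where each $X_i$ is $B^4$, $S^1\times D^3$, or a Milnor fiber of a cyclic quotient singularity. The group $\pi_1(X)$ is cyclic.
\end{enumerate}
\end{theorem}

There is no hypothesis on $\xi$. Theorems~\ref{zero} and~\ref{link} below say exactly which manifolds fill a given $\xi$. Together with Eliashberg's splitting theorem they cover every $3$--manifold with a metric of positive scalar curvature.

\begin{theorem}\label{psc}
A closed contact $3$--manifold that admits a metric of positive scalar curvature has finitely many minimal fillings up to diffeomorphism. Each of them is diffeomorphic to a Stein filling of the same contact structure.
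\end{theorem}

Write the invariants of a Seifert fibered space with orientable base of genus $g$ as $(e_0;r_1,\dots,r_n)$ with $0<r_i<1$. The Euler number is $e=e_0+\sum r_i$, and links of singularities have $e<0$.

\begin{theorem}\label{positive}
Let $M$ be such a Seifert fibered space. Suppose that $e_0\geq\max(0,2g-1)$, or that $M$ is an L--space with $g=0$ and $e>0$. Then Theorem~\ref{zero} lists the exact fillings of every contact structure on $M$, and when $g=0$ it lists all minimal weak fillings. The list is finite.
\end{theorem}

\subsection{The classification of symplectic fillings}
Let $K_0$ and $K_1$ be oriented Legendrian knots in the boundaries of fillings $X_0$ and $X_1$. Their \emph{round sum} $X_0\cup_R X_1$ is obtained by attaching a round $1$--handle along $K_0\cup K_1$, that is, a Weinstein $1$--handle followed by a Weinstein $2$--handle along $K_0\#K_1$. On the boundary this removes standard neighborhoods of the $K_i$ and glues the two resulting tori.

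A contact structure on a Seifert fibered space is \emph{zero-twisting} if some Legendrian regular fiber has contact framing equal to the framing given by the fibration. Such structures are described as follows.

\begin{construction}\label{legs}
On $\partial D^2\times S^1$ the class $[\partial D^2]+w[S^1]$ has slope $w$, so the fiber has slope $\infty$. A \emph{leg} is a tight solid torus $V$ whose boundary is identified with $\partial D^2\times S^1$ and is convex with two dividing curves of slope $\infty$. We write $w(V)$ for the slope of its meridian and call $V$ \emph{regular} if $w(V)\in\Z$. For $k\in\Z$, let $V+k$ be the same leg with the identification sheared along the fiber so that its meridian has slope $w(V)+k$.

Let $B$ be a closed oriented surface, divided into $B_+$ and $B_-$ by a nonempty multicurve $\Gamma$. Choose disjoint disks $D_1,\dots,D_n$, with $n\geq1$, each meeting $\Gamma$ in one arc. Give $(B-\bigcup D_i)\times S^1$ the $S^1$--invariant contact structure that is tangent to the fibers over $\Gamma$, positively transverse over $B_+$, and negatively transverse over $B_-$. Gluing in legs gives a contact manifold
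\[
M(B,\Gamma;V_1,\dots,V_n).
\]
When $\Gamma$ is the equator of $B=S^2$ and there are only one or two legs, we write $L(V)$ or $L(V,V')$. These are lens spaces, where we allow $S^3$ and $S^1\times S^2$.
\end{construction}

Every tight zero-twisting structure has this form, by Lemma~\ref{normal}. The fillings of $L(V)$ and $L(V,V')$ are known by \cite{El90,Li08,ER,CL}. Let $A$ be an annulus. For a compact surface $P$ with boundary, $P\times A$ is a Stein filling of the invariant structure over the double of $P$ with dividing set $\partial P$.

\begin{theorem}\label{zero}
Let $M=M(B,\Gamma;V_1,\dots,V_n)$.
\begin{enumerate}
\item If $M$ has an exact filling, then $B_+$ and $B_-$ are diffeomorphic to the same connected surface $P$.
\item Suppose this holds. Choose integers $k_i$ with $\sum k_i=0$, partition the legs $V_i+k_i$ into sets $I_1,\dots,I_m$ with one or two elements, and choose Stein fillings $X_j$ of the lens spaces $L(I_j)$. Then the round sum along Legendrian regular fibers
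\[
(P\times A)\cup_R X_1\cup_R\dots\cup_R X_m
\]
is a Stein filling of $M$. Every exact filling of $M$ is diffeomorphic to one of these.
\item If $B=S^2$, then ``exact'' may be replaced by ``minimal weak''.
\end{enumerate}
\end{theorem}

In the round sums all fibers are oriented by the circle action. When $B=S^2$ the summand $P\times A$ has no effect and can be omitted. For circle bundles with invariant contact structures, the fillings were classified by Lisi, Van Horn-Morris, and Wendl \cite{LVW}. Our use of a ruled compactification follows McDuff, Lisca, and Bhupal--Ono.

We turn to the link of a quotient singularity. Its minimal resolution is a plumbing, described by a framed link of unknots that is either a chain or a central knot with three arms. Orient the link so that adjacent knots have linking number $1$. Every tight structure on the boundary is Legendrian surgery on a Legendrian realization $\G$ of this link \cite{Ho1,Wu,Gh}, and we denote the result by $M(\G)$. As in \cite{ER}, a connected diagram is \emph{consistently stabilized} if all of its stabilizations have the same sign. It then describes $\xi_{can}$ or its conjugate. Call a sublink $S\subset\G$ \emph{admissible} if every connected piece of $\G-S$ is consistently stabilized. Each piece is again the diagram of a quotient singularity.

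\begin{theorem}\label{link}
Choose an admissible $S\subset\G$ and a Milnor fiber for each piece of $\G-S$. Form their boundary connected sum and attach Weinstein $2$--handles along $S$. The result is a Stein filling of $M(\G)$, and every minimal filling of $M(\G)$ is diffeomorphic to one of these.
\end{theorem}

When $\G$ is a chain this is the main theorem of \cite{ER}. In both theorems a filling of a piece comes with an identification of its boundary, which is used to attach the handles. The lists can contain repetitions, and we do not decide in general when two entries are diffeomorphic.

\section{Contact structures on Seifert fibered spaces}

This section fixes conventions, establishes the properties of Construction~\ref{legs}, and recalls Menke's theorem.

\subsection{Solid tori}\label{tori}
We use the classification of Giroux \cite{Gi00} and Honda \cite{Ho1}. With our slope convention, the dividing slope in a tight solid torus starts at the meridional slope and decreases as one moves away from the core. It may pass through $\infty$, but it never returns to the meridional slope. A tight structure with two dividing curves on the boundary is encoded by the minimal Farey path from the meridian to the boundary slope. Every edge but the first is a basic slice and carries a sign.

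The structure is unique when the path has one edge, and the solid torus is then a standard neighborhood of a Legendrian knot. The structure is universally tight exactly when all the signs agree. In that case it can be taken $T^2$--invariant, up to a perturbation of the boundary.

A Seifert fibered space whose legs have meridional slopes $w_i$ has $e=-\sum w_i$. For a set of legs $I$, let $w(I)$ be the sum of their meridional slopes.

\begin{lemma}\label{bound}
If $L(I)$ is tight, then $w(I)\leq0$.
\end{lemma}
\begin{proof}
We have $L(V)=L(V,V')$ with $V'$ regular and $w(V')=0$, so assume there are two legs. In the coordinates of $V$, the slopes in $L(V,V')$ decrease from $w(V)$, pass through $\infty$, and continue down to $-w(V')$. If $-w(V')<w(V)$, they return to the meridional slope of $V$.
\end{proof}

\subsection{Invariant contact structures}
An $S^1$--invariant contact form can be written $h\,dt+\beta$ away from the singular fibers, where $h$ and $\beta$ are defined on the base. For fixed $h$ the contact condition is a linear inequality in $\beta$. By Gray's theorem, an invariant structure is therefore determined by the regions $B_\pm=\{\pm h\geq0\}$ and its germ along the boundary. This is due to Lutz \cite{Lu}.

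Call a leg \emph{northern}, respectively \emph{southern}, if it is invariant over a disk meeting $\Gamma$ in one arc and has one singular fiber, lying over the interior of $B_+$, respectively $B_-$.

\begin{lemma}\label{ut}
A universally tight leg is regular, northern, or southern.
\end{lemma}
\begin{proof}
Suppose $w(V)$ has denominator $a>1$. There are exactly two universally tight legs with this meridian. In the northern and southern models, the meridional disk has $a$ dividing arcs, all boundary parallel. These models are universally tight, and their relative Euler classes are $\pm(a-1)$. So they are the two legs in question.
\end{proof}

\begin{lemma}\label{normal}
A tight zero-twisting structure on a Seifert fibered space with orientable base has the form $M(B,\Gamma;V_1,\dots,V_n)$.
\end{lemma}
\begin{proof}
Around each singular fiber choose a vertical torus containing a Legendrian push-off of the zero-twisting fiber, with the tori disjoint. If there is no singular fiber, use one regular fiber instead. When the tori are made convex their dividing curves are vertical. By passing to parallel tori inside the solid tori, we may assume each has two dividing curves. The complement of the solid tori is a product with a tight structure and vertical dividing curves on its boundary. Such a structure is $S^1$--invariant \cite{Gi01}, \cite[Section~4.3]{Ho2}. Extend its dividing set over each $D_i$ by an arc.
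\end{proof}

\begin{lemma}\label{move}
Suppose $B_+$ and $B_-$ are connected. Then $M(B,\Gamma;V_1,\dots,V_n)$ does not depend on the position or order of the disks $D_i$. It is unchanged if each $V_i$ is replaced by $V_i+k_i$ with $\sum k_i=0$.
\end{lemma}
\begin{proof}
The second statement follows by changing the trivialization over $B-\bigcup D_i$. A regular leg with $w=0$ is part of the invariant region. So by the second statement, regular legs only affect the Euler number.

If $V_i$ is not regular, its outermost basic slice has a sign, and it is also the outermost basic slice of a northern or a southern leg. Thus the invariant structure extends over $D_i-D_i'$, where $D_i'$ is a smaller disk in the interior of $B_+$ or $B_-$. Any two arrangements of the labeled disks $D_i'$ in the connected surfaces $B_\pm$ differ by a diffeomorphism preserving $\Gamma$. The claim now follows from the uniqueness of invariant structures.
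\end{proof}

\begin{lemma}\label{planar}
If $B=S^2$ and $\Gamma$ is connected, then $M(B,\Gamma;V_1,\dots,V_n)$ is supported by a planar open book. Hence its minimal weak fillings are deformation equivalent to Stein fillings.
\end{lemma}
\begin{proof}
If all the legs are regular, the manifold has an open book with annular pages, and the Legendrian fibers are cores of pages. A general leg is obtained from a regular leg by negative contact surgery on its core. This is Legendrian surgery on a sequence of stabilized push-offs of the core \cite{DG}. These knots lie on pages of a planar stabilization of the open book, exactly as in the case of three legs \cite{LS}. The last statement is due to Wendl \cite{We} and Niederkr\"uger and Wendl \cite{NW}.
\end{proof}

\subsection{Decomposing fillings along tori}
A convex torus is \emph{mixed} if it lies between two basic slices of opposite sign.

\begin{theorem}[Menke, see \cite{CM}]\label{menke}
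Let $T$ be a mixed torus with dividing slope $s$ in the boundary of a strong, respectively exact, filling $X$. Then there is a slope $m$ that has a Farey edge to $s$ and lies outside the closed interval of slopes spanned by the two basic slices, with the following property. Cut $\partial X$ along $T$ and glue in two tight solid tori with meridian $m$. The result has a weak, respectively exact, filling from which $X$ is obtained by attaching a round $1$--handle along the Legendrian cores of these solid tori.
\end{theorem}

For us $T$ will always bound a solid torus, so one of the two new manifolds is a lens space. A connected weak filling with a lens space in its boundary has no other boundary component \cite{Et}. The conclusion is then that $X=X'\cup_RX''$, where $X''$ fills the lens space. If $X$ is minimal, so are $X'$ and $X''$. We also use that a weak filling of a rational homology sphere can be deformed near its boundary to a strong filling \cite{OO99}.

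\section{Decomposing fillings of zero-twisting structures}

We first prove Theorem~\ref{zero} for invariant contact structures, in a more precise form.

\begin{proposition}\label{invariant}
Suppose every leg of $M=M(B,\Gamma;V_1,\dots,V_n)$ is universally tight, and let $X$ be a strong filling of $M$. Then $B_+$ and $B_-$ are connected and diffeomorphic. If $X$ is exact, it is diffeomorphic to a round sum as in Theorem~\ref{zero}, in which every set $I_j$ with two elements consists of a northern leg and a southern leg. On the boundary, the diffeomorphism preserves the oriented fibers and carries each leg to the corresponding leg.
\end{proposition}

\subsection{A compactification}\label{cap}
By Lemma~\ref{ut} the contact structure has an invariant form $\alpha$. Let $h=\alpha(\partial_t)$. We may assume that $\alpha$ is $T^2$--invariant near the singular fibers. We may also assume that $\alpha=d\varphi+h\,dt$ near $\Gamma$, where $\varphi$ is an angular coordinate along $\Gamma$ and $h$ is a normal coordinate.

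Attach the symplectization $([0,\infty)\times M,d(e^s\alpha))$ to $X$. The action of $\partial_t$ has moment map $e^sh$, and near $\Gamma$ the action of $\partial_\varphi$ has moment map $e^s$. For $R'\gg R\gg0$, keep $X$ together with the region
\[
\{\,|e^sh|\leq R,\ e^s\leq R'\,\}.
\]
The face $e^s=R'$ lies over the collar of $\Gamma$. Collapse $\partial_t$ on the faces $e^sh=\pm R$ and $\partial_\varphi$ on the face $e^s=R'$, as in \cite{Le}. This gives a closed symplectic orbifold with one toric singular point for each singular fiber. Resolve these points by truncating the corners of their moment images.

We obtain a closed symplectic manifold $(Z,\omega)$ containing a configuration $D$ of symplectic surfaces that meet orthogonally. It has three kinds of components.
\begin{itemize}
\item Each component of $B_\pm$ gives a surface $C$, obtained by collapsing each of its boundary circles to a point.
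\item Each component of $\Gamma$ gives a sphere $F$ that meets the two adjacent surfaces $C$ once. The neighboring edges of the moment image are parallel, so $F\cdot F=0$.
\item Each singular fiber gives a chain of spheres, which we call a \emph{tail}. One end of the tail meets the corresponding surface $C$ once.
\end{itemize}
The complement of a regular neighborhood of $D$ is $X$. The fibers of $M$ are the normal circles of the surfaces $C$, and the singular legs lie over the tails. If $X$ is exact, then $e^s\alpha$ extends to a primitive of $\omega$ on $Z-D$. Every cut was made at a positive value of a moment map, so
\begin{equation}\label{wrap}
[\omega]=\sum z_i[E_i]\qquad\text{with all } z_i>0,
\end{equation}
where the $E_i$ are the components of $D$.

\subsection{The ruling}\label{ruling}
Fix one of the spheres $F$, and let $C_+$ and $C_-$ be the two surfaces it meets. By McDuff's theorem \cite{McD}, $Z$ is a blowup of a ruled surface, so $b_2^+(Z)=1$. Choose a compatible $J$ for which $D$ is holomorphic. Every irreducible $J$--curve meets $F$ nonnegatively, and $[F]$ is primitive because $F\cdot C_+=1$.

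Embedded $J$--spheres in the class $[F]$ are automatically regular and pairwise disjoint, and they foliate an open set. Consider a Gromov limit of such spheres. If it is irreducible, it is embedded by the adjunction formula. Otherwise each component $E$ has $E\cdot F=0$ and area less than $\omega(F)$, so $E\cdot E<0$ by the light cone lemma. By compactness there are only finitely many curves $E$ that occur in this way. Their union $Z_0$ is disjoint from the embedded spheres, and $Z-Z_0$ is connected. Hence the embedded spheres fill $Z-Z_0$.

A reducible limit is connected and has zero intersection with every curve in $Z_0$, so it fills a whole component of $Z_0$. It meets each of $C_\pm$ in exactly one point. We thus have a continuous map
\[
\pi\colon Z\to C_+
\]
that is a smooth bundle of symplectic spheres away from finitely many singular fibers. Both $C_+$ and $C_-$ are sections.

Any other sphere $F'$ of $D$ that comes from $\Gamma$ is disjoint from $F$ and has square zero, so it is a regular fiber of $\pi$. It therefore meets $C_+$ and $C_-$. Every component of $B_\pm$ is adjacent to a component of $\Gamma$, so there are no other surfaces $C$. Since $C_+$ and $C_-$ have the same genus, $B_+$ and $B_-$ are connected and diffeomorphic. This proves the first claim of Proposition~\ref{invariant}.

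A tail is connected and disjoint from $F$, so it lies in one singular fiber. That fiber meets $C_+$ once and $C_-$ once. Consequently,
\begin{equation}\label{two}
\text{a singular fiber contains at most one northern and one southern tail.}
\end{equation}

\subsection{Cutting the base}
We now assume that $X$ is exact and finish the proof.

\begin{proof}[Proof of Proposition~\ref{invariant}]
Remove from $C_+$ small disks around the images of the spheres $F$, leaving a surface $P\cong B_+$. Regular neighborhoods of $D$ are unique up to isotopy, so we may use one adapted to $\pi$. Then $X$ is $\pi^{-1}(P)$ minus a neighborhood of $C_\pm$ and the tails. Over the regular values of $\pi$ it is an annulus bundle.

Group the singular legs according to the fiber of $\pi$ that contains their tails, and put each regular leg in a group by itself. By \eqref{two} the groups have the required form. Choose disjoint disks $\Delta_1,\dots,\Delta_m\subset P$, one for each group and each meeting $\partial P$ in one arc. We require that $\Delta_j$ contain the images of the tails of its own group, and that every singular value lie in the interior of some $\Delta_j$.

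Let $X_j$ be the part of $X$ over $\Delta_j$. The rest of $X$ is an oriented annulus bundle over a copy of $P$ that does not exchange the ends of the annulus, so it is $P\times A$. Each $X_j$ is glued to it along the product of an arc and an annulus. Such a gluing is a round $1$--handle attached along cores of annuli, with the annulus framing. These cores are regular fibers of the boundary, with the fibration framing. It remains to show that $X_j$ is a Stein filling of the lens space of its group.

Glue $S^2\times D^2$ to $\pi^{-1}(\Delta_j)$ to get a closed manifold $Z_j$ over $S^2$. By Moser's argument we can choose the gluing so that $C_\pm$ extend as constant sections and $\omega$ restricts to a fixed area form $\sigma$ on the fibers near $\partial\Delta_j$. There $\omega=\sigma+d\lambda$, where $\lambda$ vanishes on the fibers. Cutting off $\lambda$ extends $\omega$ to a closed form $\eta$ on $Z_j$ that is positive on the new fibers.

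Let $\beta$ be a nonnegative $2$--form on the base that is positive on the closed new disk and vanishes near the singular values. For large $K$ the form
\[
\omega_j=\eta+K\pi^*\beta
\]
is symplectic. Over $\Delta_j$ this holds for all $K\geq0$, and over the new disk it is Thurston's argument. Let $D_j\subset Z_j$ be the union of the two sections, the central fiber $F_j$ of the new disk, and the tails of the group. Then $X_j$ is the complement of a neighborhood of $D_j$. For large $K$, the configuration $D_j$ is a linear chain of symplectic spheres meeting orthogonally:
\[
(\text{northern tail})\text{ --- }C_+\text{ --- }F_j\text{ --- }C_-\text{ --- }(\text{southern tail}),
\]
where either tail may be empty.

Over $\Delta_j$ the class $[\omega_j]$ is given by the terms of \eqref{wrap} that meet $\pi^{-1}(\Delta_j)$. A class on $Z_j$ that vanishes over $\Delta_j$ is a multiple of $[F_j]$. So for large $K$, the class $[\omega_j]$ is a combination of the components of $D_j$ with positive coefficients $z_i$.

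By the neighborhood theorem for such configurations \cite{GS}, a neighborhood of $D_j$ is toric. Its edges lie on the lines $\langle\nu_i,\cdot\rangle=z_i$, where the primitive normals $\nu_i$ are determined by the self-intersection numbers. Indeed, the edges of this polygonal path have the correct lengths $\omega_j(E_i)$. Since each $z_i$ is positive, the radial Liouville field points toward $D_j$. Thus $X_j$ is a strong filling of a toric contact manifold. It is minimal because $\omega_j$ is exact on it.

The circle that fixes $C_\pm$ acts on this contact manifold with base $S^2$ and connected dividing set. Its singular fibers are those described by the tails, and they lie on the same sides as in $M$. By Lemma~\ref{ut} and the uniqueness of invariant structures, it is $L(I_j)$, where $I_j$ consists of shifts $V_i+k_i$ of the legs in the group. By Lemma~\ref{planar}, $X_j$ is deformation equivalent to a Stein filling.

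Finally, all our identifications of boundaries preserve the fibers and the legs. Euler numbers add under round sums along regular fibers, so $\sum k_i=0$.
\end{proof}

\subsection{General legs}
\begin{proof}[Proof of Theorem~\ref{zero}]
A round sum along Legendrian fibers acts on the boundary by taking the connected sum of the bases at points of $\Gamma$. By Lemma~\ref{move}, every round sum in (2) is therefore a Stein filling of $M$.

We prove (1) and the rest of (2) by induction on the total number of edges in the Farey paths of the legs. We include in the induction the statement that the diffeomorphism carries each leg to the corresponding leg. If all the legs are universally tight, apply Proposition~\ref{invariant}.

Otherwise some $V_i$ has two adjacent edges of opposite sign, and so contains a mixed torus $T$. Theorem~\ref{menke} gives $X=X'\cup_RX''$. Here $X''$ fills a lens space, and $X'$ fills the manifold obtained by replacing the solid torus inside $T$ with a standard neighborhood of a Legendrian knot $K$. This changes $V_i$ into a solid torus $V_i'$, which is tight because $\partial X'$ is fillable. So $V_i'$ is a leg. Its path is shorter, since at least two edges inside $T$ were replaced by one. The pair $(B,\Gamma)$ has not changed, and (1) follows.

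By induction $X'$ is a round sum of $P\times A$ and Stein fillings $X_j'$. The framed knot $K$ lies in the leg $V_i'+k_i$ of one of them, say $X_1'$. Put $X_1=X_1'\cup_RX''$. This is a Stein filling of the lens space obtained from $\partial X_1'$ by changing $V_i'$ back to $V_i$. Replacing $X_1'$ by $X_1$ gives the required description of $X$.

Now let $B=S^2$. If $\Gamma$ is connected, (3) follows from Lemma~\ref{planar}. Suppose $\Gamma$ is disconnected and $M$ is weakly fillable, and choose such an $M$ with the fewest edges in its legs. Legendrian surgery on a fiber over $\Gamma$ preserves weak fillability. It keeps $\Gamma$ and only shifts one leg, changing the Euler number by one. So we may assume that $e\neq0$. Then $M$ is a rational homology sphere and is strongly fillable. By Proposition~\ref{invariant}, some leg contains a mixed torus. Theorem~\ref{menke} then gives a weakly fillable example with fewer edges, which is a contradiction.
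\end{proof}

\section{Decomposing fillings of links of quotient singularities}

We start by recording how to recognize $\xi_{can}$. Compare \cite{EOT}.

\begin{lemma}\label{d3}
Among the tight structures on the link of a quotient singularity, $\xi_{can}$ and its conjugate are the only ones that minimize the invariant $d_3$. They are given by the consistently stabilized diagrams. Every minimal filling of either is diffeomorphic to a Milnor fiber, whose Stein structure can be chosen to induce the given contact structure.
\end{lemma}
\begin{proof}
Let $Q$ be the linking matrix of $\G$, with diagonal entries $-a_i$, and let $\rho$ be the vector of rotation numbers. Then $|\rho_i|\leq a_i-2$, and $d_3$ equals $\frac14\rho^TQ^{-1}\rho$ plus a constant. The graph is connected and negative definite, so all entries of $Q^{-1}$ are negative. Thus the minimum is attained exactly when $\rho=\pm(a_i-2)_i$. By adjunction this is the Chern class of the minimal resolution, which deforms to a Stein filling of $\xi_{can}$.

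Minimal fillings of $\xi_{can}$ are diffeomorphic to Milnor fibers by \cite{Li08,NP,OO05,BO,PPSU}. The contact structure pulled back from the Milnor fiber minimizes $d_3$, so it is $\xi_{can}$ or its conjugate. Conjugate the Stein structure if necessary.
\end{proof}

Theorem~\ref{link} follows by repeated use of the next proposition.

\begin{proposition}\label{delete}
Suppose $\G$ is connected and not consistently stabilized, and let $X$ be a minimal filling of $M(\G)$. Then there is a knot $K$ of $\G$ such that $X$ is diffeomorphic to a minimal filling of $M(\G-K)$ with a $2$--handle attached along $K$.
\end{proposition}

\subsection{Inconsistency along one arm}
Suppose first that $\G$ is a chain, or that the chain $\mathcal C$ formed by the central knot and one arm is not consistently stabilized. The argument of \cite[Section~3]{ER} and \cite{CL} applies, and we recall why.

The first knot of $\mathcal C$ is a stabilization of the Legendrian unknot $U$ with $tb=-1$. We can place all of $\mathcal C$ in a standard neighborhood of $U$ that misses the other arms. Surgery turns this neighborhood into a solid torus $V$. Its decorated path is that of the lens space $M(\mathcal C)$, without the last unsigned edge. So $V$ contains a mixed torus.

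The slopes allowed by Theorem~\ref{menke} are computed in \cite[Sections~2.4 and~3]{ER}. Each of them is the meridian of a knot $K$ of $\mathcal C$. Splitting with that slope replaces $V$ by surgery on the part of $\mathcal C$ before $K$, and splits off the lens space of the part after $K$. The round handle is a $1$--handle together with the $2$--handle along $K$. All of this takes place in $V$, so the other arms play no role. This proves Proposition~\ref{delete} in this case.

\subsection{Inconsistency across the central knot}
In the remaining case the central knot is not stabilized, each arm is consistently stabilized, and two arms have opposite signs. The multiplicities of the singular fibers are $(2,2,q)$ or $(2,3,q)$ with $q\leq5$ in the second case. An arm of multiplicity $2$ is a single unstabilized knot, so we are in the second case. A stabilized arm of multiplicity $3$ is a single $(-3)$--framed knot, which we call $K_+$. Thus the Seifert invariants are
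\[
(-2;\tfrac12,\tfrac13,r).
\]
After conjugating, $K_+$ is stabilized positively and the third arm is stabilized negatively.

Choose coordinates in which the three solid tori have meridional slopes $\frac12$, $\frac23$, and $-r$. Deleting the third arm leaves a tight lens space $L$, in which the third meridional slope is $0$. The third arm is attached inside a standard neighborhood $N$ of the $tb=-1$ meridian $\mu$ of the central knot. This is a regular fiber with twisting $-1$, so $\partial N$ has dividing slope $-1$. Write
\[
M(\G)=O\cup W,\qquad O=L-N,
\]
where $W$ is the solid torus produced by the third arm. It is universally tight, and its path has at least one signed edge.

\begin{lemma}\label{hidden}
There is a basic slice in $O$ along $\partial O$ with slopes $-1$ and $-\frac87$. Outside of it, the contact structure on $O$ is invariant and transverse to the fibers, up to a perturbation of the boundary. This basic slice and the outermost basic slice of $W$ have opposite signs.
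\end{lemma}
\begin{proof}
The meridional slopes of $L$ add up to $\frac76>0$, so $L$ has an invariant contact structure transverse to the fibers. It is a connection with total curvature $\frac76$. We may put curvature $c$ in a round disk about the third marked point, where $\frac87<c<\frac76$. The invariant tori over this disk realize all slopes from $0$ to $-c$. A convex perturbation of the torus of slope $-1$ bounds a standard neighborhood of a Legendrian fiber $\mu'$ with twisting $-1$. The complement of this neighborhood has the first two properties in the lemma.

The lens space $L$ has exactly two tight structures, and they are conjugate. So we may assume that the invariant structure is the one in the diagram. We claim that a contactomorphism isotopic to the identity takes $\mu$ to $\mu'$. Each knot lies on a vertical Heegaard torus with twisting $-1$. When this torus is made convex, it has two dividing curves of integer slope. The Heegaard tori of $L$ have slopes between $-\frac23$ and $\frac12$, so the slope is $0$. The tight structures on the two sides are determined by the structure on $L$. The two tori are therefore related by a contactomorphism, and both knots are ruling curves of slope $\infty$. This proves the claim.

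Suppose the two basic slices had the same sign. Then $W$ together with the layer out to slope $-c$ would be universally tight, and so invariant and transverse to the fibers. The whole contact structure would be invariant and transverse, which makes it $\xi_{can}$ or its conjugate. This contradicts Lemma~\ref{d3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{delete} in the remaining case]
By Lemma~\ref{hidden} the torus $\partial O$ is mixed. Suppose the first stabilized knot of the third arm is its $j$th knot. Then the outermost edge of $W$ runs from $-1+\frac1{j+1}$ to $-1$. Theorem~\ref{menke} gives $X=X'\cup_RX''$, where $X'$ fills the union of $O$ and a solid torus, and the meridian $m$ of that solid torus is one of
\[
-1+\tfrac1l\ \ (1\leq l\leq j),\qquad \infty,\qquad -1-\tfrac1l\ \ (1\leq l\leq6).
\]
The first two kinds of slopes behave as they do for lens spaces. Filling $O$ with slope $-1+\frac1l$ is Legendrian surgery on the first $l-1$ knots of the arm, so $K$ is the $l$th knot. Filling with slope $\infty$ is contact $(+1)$--surgery on $\mu$. This cancels the central knot, which is then $K$.

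Now let $m=-1-\frac1l$, and write $M_l=\partial X'$. In the new solid torus the slopes decrease from $m$, pass through $\infty$, and continue down to $-1$. This solid torus has a unique tight structure, so we can take it to be $T^2$--invariant with the same sign as the adjacent layer of $O$. Then $M_l$ is invariant, and its dividing set is one circle around the third marked point. We may name the sides so that
\[
M_l=M(S^2,\Gamma;V_1,V_2,V_3),\qquad w(V_1)=\tfrac12,\quad w(V_2)=\tfrac23,\quad w(V_3)=-1-\tfrac1l,
\]
where $V_1$ and $V_2$ are northern. The leg $V_3$ is southern, or regular if $l=1$.

By Lemma~\ref{planar} we may assume $X'$ is Stein, and we apply Proposition~\ref{invariant}. The numbers $w(I_j)$ are nonpositive by Lemma~\ref{bound}, and their sum is $\frac16-\frac1l$. At least one of $V_1$ and $V_2$ is in a set by itself. Such a set has $w\leq-\frac12$ for $V_1$ and $w\leq-\frac13$ for $V_2$. Hence $l\leq2$.
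\begin{itemize}
\item If $l=2$, the sum is $-\frac13$. So $V_2$ is by itself, with $w=-\frac13$.
\item If $l=1$, all three legs are by themselves and the sum is $-\frac56$. Again the set containing $V_2$ has $w=-\frac13$.
\end{itemize}
In both cases the lens space of $V_2$ is $S^3$, and its filling is $B^4$. The regular fiber is an unknot in this $S^3$, so the round sum with $B^4$ is the attachment of a $2$--handle. Thus $X'$ is obtained from a Stein domain $X_0'$ by attaching a $2$--handle along a regular fiber. The boundary of $X'_0$ is $M_l$ with $V_2$ replaced by a regular leg of slope $1$. The handle changes that slope to $\frac23$, so its framing is $-3$ relative to the fibration.

The lens space $\partial X_0'$ is $T^2$--invariant. Starting from the core of $V_3$, its slopes decrease from $m$, pass through $\infty$, and end at the other meridian $-\frac32$. In particular, it contains a convex torus of slope $-1$. So the framed core of $V_3$, along which $X''$ is attached, is Legendrian in $\partial X_0'$. Put $X_0=X_0'\cup_RX''$.

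The boundary of $X_0$ is the union of $W$ and a tight solid torus with meridian $-\frac32$ and dividing slope $-1$. These two slopes share a Farey edge, so that tight structure is unique. The same description holds for $M(\G-K_+)$, so $X_0$ is a Stein filling of $M(\G-K_+)$. Finally, $X$ is obtained from $X_0$ by attaching a $(-3)$--framed $2$--handle along a regular fiber, which is a meridian of the central knot. This is the handle along $K_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{link}]
Each manifold in the list is a Stein filling, by Lemma~\ref{d3}. For the converse, apply Proposition~\ref{delete}. If $\G-K$ is disconnected, then $M(\G-K)$ is a contact connected sum. By Eliashberg's theorem \cite{El90}, its filling is obtained by attaching $1$--handles to a filling of the disjoint union of the summands. This filling has one component for each summand. Otherwise we could cap off all but one boundary component with $b_2^+>0$, although fillings of these manifolds are negative definite \cite{Li98}. Continue with each piece until all of them are consistently stabilized, and then apply Lemma~\ref{d3}.
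\end{proof}

\section{Counting fillings}

\subsection{General results}
\begin{proof}[Proof of Theorem~\ref{positive}]
These manifolds have no tight structures with negative maximal twisting. For $e_0\geq\max(0,2g-1)$ this follows from Massot's existence criterion \cite{Mas}. For L--spaces with $e>0$ it is due to Wu \cite{Wu} and Lisca and Stipsicz \cite{LS} when there are three singular fibers, and it follows from \cite[Proposition~1.7]{CaM} in general. So Lemma~\ref{normal} and Theorem~\ref{zero} apply.

For a fixed partition, $L(I_j)$ depends only on the sum of the shifts in $I_j$. These sums add up to zero and are bounded above by Lemma~\ref{bound}, so only finitely many occur. Each $L(I_j)$ has finitely many minimal fillings and a finite mapping class group. Hence the list is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spherical}]
For (1), describe $X$ as in Theorem~\ref{link}. Conjugate the Stein structures on those Milnor fibers whose diagrams are negatively stabilized, and use only positive stabilizations for the knots of $S$. The smooth manifold does not change, and it is now a Stein filling of $\xi_{can}$ or its conjugate. By Lemma~\ref{d3} it is a Milnor fiber.

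In (2), $M$ is an L--space with $e>0$ and three singular fibers, so Theorem~\ref{zero} applies with three legs. At least one leg $V$ is in a set by itself. Let $X_1$ be the filling of $L(V)$, and let $X_2$ be the round sum of the other summands. Then $X=X_1\cup_RX_2$, and $X_2$ also fills a lens space. By (1), each $X_i$ has the stated form.

The regular fiber of $L(V)$ is the core of a Heegaard solid torus, so it generates $\pi_1(L(V))$. Since $X_1$ is Stein, it also generates $\pi_1(X_1)$. The round handle identifies this fiber with a loop in $X_2$. Thus $\pi_1(X)$ is a quotient of the cyclic group $\pi_1(X_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{psc}]
By Perelman's work, the manifold is a connected sum of spherical manifolds and copies of $S^1\times S^2$. As in the proof of Theorem~\ref{link}, a minimal filling is obtained by attaching $1$--handles to minimal fillings of the spherical summands. So it is enough to treat spherical manifolds. For $e>0$ and three singular fibers, use Theorem~\ref{positive}. For links of quotient singularities, use Theorem~\ref{link}. There are finitely many sublinks $S$ and finitely many Milnor fibers, and spherical manifolds have finite mapping class groups \cite{McC}.
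\end{proof}

\subsection{Specific results}
\begin{example}
The manifold with invariants $(-1;\frac12,\frac12,\frac12)$ has three legs, each northern or southern, and their slopes add up to $-\frac12$. If all three are on the same side, then Proposition~\ref{invariant} allows no pairs, and the sum would be at most $-\frac32$. So this structure has no filling, in agreement with \cite{GLS}. Otherwise one pair has $w=0$ and the remaining leg has $w=-\frac12$. The only minimal filling is then $(S^1\times D^3)\cup_RB^4$, a disk bundle over $\mathbb{RP}^2$.
\end{example}

\begin{example}
Consider $(-2;\frac12,\frac13,\frac15)$, with rotation numbers $1$ and $-3$ on the $(-3)$-- and $(-5)$--framed knots. The minimal admissible sublinks are these two knots and the central knot. Deleting the $(-3)$--framed knot leaves the universally tight $L(13,9)$, which has two minimal fillings. The other two choices leave lens spaces that are filled only by their plumbings. So this contact structure has exactly two minimal fillings, with $b_2=4$ and $b_2=2$.
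\end{example}

\begin{remark}
Lemma~\ref{hidden} uses the inequality $\frac12+\frac23>1$. For a general star-shaped plumbing, the corresponding inequality can fail for every arm, and our argument then finds no mixed torus. We have no result in that case.
\end{remark}

\begin{question}
For Legendrian surgery on an arbitrary negative definite plumbing tree, is every minimal filling obtained from fillings of consistently stabilized subtrees by attaching the remaining handles?
\end{question}

\end{document}
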